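\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{leftmargin=*,label=(\roman*)}

\newtheorem{bigthm}{Theorem}
\newtheorem{bigcor}[bigthm]{Corollary}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nrem}{Remark}

\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\MString}{\mathbf{MString}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\TopO}{\mathrm{Top}/\mathrm{O}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

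\begin{document}

\title{On circle actions on exotic simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the existence of a smooth circle action on a closed simply connected manifold of high dimension depends on the smooth structure. For $n\ge13$, almost every smooth structure on the product of $n$ two-spheres admits no diffeomorphism of order three, and hence no nontrivial circle action. Among these are manifolds with periodic diffeomorphisms of every order prime to three.
\end{abstract}

\maketitle

The \emph{degree of symmetry} of a closed smooth manifold $M$ is the largest dimension of a compact Lie group acting smoothly and effectively on $M$. It is positive precisely if $M$ has a nontrivial smooth circle action. Its dependence on the smooth structure has been studied since the 1960s, above all for exotic spheres, which are far less symmetric than the standard one by work of Hsiang--Hsiang \cite{HH}, Schultz \cite{Sch71}, Lawson--Yau \cite{LY}, and others. None of these upper bounds reaches zero, and Schultz's question \cite{Sch85} of whether every exotic sphere has a circle action is still open (see \cite{BoQ,BaQ}). It is the best known instance of the following problem.

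\begin{quote}
\emph{Can a change of smooth structure remove all circle actions from a closed simply connected manifold of dimension at least five?}
\end{quote}

If one drops either hypothesis, then the answer is known to be yes. The connected sum of a torus with an exotic sphere has no circle action (see \cite{AB,CWY}), and neither does a Dolgachev surface, although it is homeomorphic to a rational surface \cite{Don,Fin}. These examples rely on the fundamental group and on gauge theory, respectively. In the remaining case, the standard obstructions to circle actions come from the $\hat{A}$-genus \cite{AH} and from the cohomology ring \cite{Pup}, and both are homeomorphism invariants. We are not aware of an earlier example in that case.

In this paper we solve the problem in the affirmative, using the homogeneous space
\[P_n=S^2\times\dots\times S^2\qquad(n\text{ factors}),\]
on which $\SO(3)^n$ acts effectively. By a \emph{smoothing} of $P_n$ we mean a smooth structure on the underlying topological manifold. Smoothings fall into finitely many concordance classes, and concordant smoothings are diffeomorphic.

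\begin{bigthm}\label{thm:main}
For $n\ge13$, there are smoothings of $P_n$ that admit no diffeomorphism of order $3$. In fact, the proportion of concordance classes of smoothings that do admit one is at most
\[3^{\,n(n-1)+1-\binom{n-3}{4}}.\]
\end{bigthm}

This bound is $3^{-53}$ for $n=13$ and decreases to zero as $n$ grows.

\begin{bigcor}\label{cor:circle}
In every even dimension $2n\ge26$, there is a closed smooth manifold that is homeomorphic to $P_n$ and has no nontrivial smooth circle action. Every Riemannian metric on it has a finite isometry group.
\end{bigcor}

The loss of symmetry can be confined to the prime $3$. In particular, a simply connected manifold can have periodic diffeomorphisms of arbitrarily large order without having a circle action.

\begin{bigthm}\label{thm:orders}
For $n\ge13$, there is a smoothing of $P_n$ that admits a diffeomorphism of order $r\ge1$ if and only if $r$ is not divisible by $3$.
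\end{bigthm}

Our starting point is an idea of Krannich \cite[Section 2.2]{Kra}. He observed that twisting a collar around a disc in a highly connected manifold $Y$ by a class $\gamma\in\pi_i\SO(\dim Y)$ results in a bundle over $S^i$ whose total space represents the product $J(\gamma)\cdot[Y]$ in a suitable bordism ring. For a homotopy $10$-sphere $\Sigma$ of order $3$, he used that $\nu\cdot[\Sigma]$ is nonzero in string bordism, where $\nu$ generates $\pi_3\bfS$. We apply the same principle to many submanifolds of a smoothing $M$ of $P_n$ at once. Each five-element subset $S$ of $[n]=\{1,\dots,n\}$ determines a $10$-dimensional submanifold, whose $3$-local string bordism class is $u_S(M)\cdot[\Sigma]$ for some $u_S(M)\in\bfF_3$. A periodic diffeomorphism need not preserve these submanifolds, but it does impose linear equations on their bordism classes.

\begin{bigthm}\label{thm:equations}
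Let $n\ge6$, and let $M$ be a smoothing of $P_n$ with a diffeomorphism of order $3$ that acts trivially on $\oH^*(M;\bfZ)$. Then at least one of the following holds.
\begin{enumerate}
\item There is a nonzero $n\times n$ matrix $(a_{ij})$ over $\bfF_3$ with zero diagonal such that
\[\sum_{i,j\in T}a_{ij}\,u_{T\setminus\{j\}}(M)=0\quad\text{for all }T\subset[n]\text{ with }|T|=6.\]
\item There is a nonzero vector $(c_i)\in\bfF_3^n$ such that
\[u_S(M)\sum_{i\in S}c_i=0\quad\text{for all }S\subset[n]\text{ with }|S|=5.\]
\end{enumerate}
\end{bigthm}

The $\binom n5$ numbers $u_S(M)$ can be prescribed freely, whereas the equations depend on at most $n^2$ parameters. Theorem~\ref{thm:main} follows by counting.

\begin{nrem}\
\begin{enumerate}
\item We do not answer Schultz's question for spheres. A homotopy sphere provides only one bordism class to work with, and the resulting condition can be met (see Remark~\ref{rem:sphere}).
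\item The use of products with the image of $J$ to restrict actions on homotopy spheres goes back to Schultz \cite{Sch71}. Krannich--Randal-Williams \cite{KRW} have recently given a homotopy-theoretic criterion for a homotopy sphere to have an action of a cyclic group of prime order with two fixed points. Lemma~\ref{lem:trivial} is an instance of Puppe's method of viewing equivariant cohomology as a deformation of the cohomology ring \cite{Pup}.
\item Bustamante--Tshishiku \cite{BT} found smoothings without any periodic diffeomorphisms on certain hyperbolic manifolds with large isometry groups. Their examples are aspherical, and the underlying manifolds have no circle actions to begin with.
\end{enumerate}
\end{nrem}

\section{Exotic spheres and smoothings of products of spheres}
We first collect the facts on string bordism and smoothing theory that we need, and then define the numbers $u_S(M)$.

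\subsection{String bordism at the prime 3}\label{sec:bordism}
Write $\bfR=\MString_{(3)}$. A \emph{$p_1$-structure} on an oriented virtual vector bundle $\xi$ over a finite complex $X$ is a lift of its classifying map to the homotopy fibre $F$ of $p_1\colon\BSO\ra K(\bfZ_{(3)},4)$. One exists if and only if $p_1(\xi)$ vanishes in $\oH^4(X;\bfZ_{(3)})$, and then the homotopy classes of $p_1$-structures form a torsor under $\oH^3(X;\bfZ_{(3)})$. The map $\mathrm{BString}\ra F$ is a $3$-local equivalence, so the Thom spectrum of $F$ localises to $\bfR$. A $p_1$-structure $\theta$ therefore determines a Thom class $U_\theta\colon X^\xi\ra\Sigma^{\operatorname{rk}\xi}\bfR$, compatibly with pullbacks and direct sums.

If $\oH^3(X;\bfZ_{(3)})=0$, then $p_1$-structures are unique. In this case, a complex vector bundle $W$ of rank $r$ with $p_1(W)=0$ has a canonical Euler class $e(W)\in\bfR^{2r}(X)$. If moreover $X$ is a closed oriented $d$-manifold with $p_1(X)=0$, then the Pontryagin--Thom collapse $\bfS\ra X^{-TX}$ gives a canonical integration map
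\[\textstyle\int_X\colon\bfR^k(X)\lra\pi_{d-k}\bfR,\]
and $\int_X1$ is the bordism class $[X]$.

\subsection{Exotic spheres}
The group of homotopy $10$-spheres is $\Theta_{10}\cong\bfZ/6$ \cite{KM}. Fix an element $\Sigma$ of order $3$, and let $\nu\in\pi_3\bfS$ be the image of a generator $\gamma\in\pi_3\SO$ under the $J$-homomorphism. We use the following known calculation.

\begin{thm}\label{thm:input}
We have $\pi_0\bfR=\bfZ_{(3)}$. The groups $\pi_3\bfR$, $\pi_{10}\bfR$, and $\pi_{13}\bfR$ are cyclic of order $3$, generated by $\nu$, $[\Sigma]$, and $\nu\cdot[\Sigma]$, respectively.
\end{thm}

The groups are computed in \cite{Gia,HR}. The product $\nu\cdot[\Sigma]$ is, up to sign, the image of $\alpha_1\beta_1$, and it is nonzero because it is detected by topological modular forms; see \cite[Section 2.2]{Kra}.

\subsection{Smoothing theory}\label{sec:smoothing}
Let $N$ be a compact smooth manifold of dimension at least $6$. By Kirby--Siebenmann \cite[Essays I and IV]{KS}, the smooth structures on $N$ that agree with the given one near $\partial N$ are classified up to concordance by their \emph{difference classes} in the finite abelian group $[N/\partial N,\TopO]$. Difference classes are additive under a change of the reference structure. They are compatible with restriction to open subsets, with extension from submanifolds of codimension zero, and with taking products with a smooth manifold. Concordant structures are related by a homeomorphism isotopic to the identity. Finally, $\pi_{10}(\TopO)=\Theta_{10}$, and taking the connected sum of a closed oriented $10$-manifold $Y$ with $\Sigma$ adds the pullback of $\Sigma$ along a map $Y\ra S^{10}$ of degree one.

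\subsection{Characteristic numbers of smoothings}
Fix $n\ge6$ and write $P=P_n$. Let $x_i\in\oH^2(P;\bfZ)$ be the pullback of the generator along the $i$th projection $P\ra S^2$, so that
\[\oH^*(P;\bfZ)=\bfZ[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2).\]
Let $L_i$ be the line bundle with first Chern class $x_i$. Its Euler class $\bx_i=e(L_i)\in\bfR^2(P)$ is the pullback of the standard generator of $\bfR^2(S^2)=\bfZ_{(3)}$. In particular, $\bx_i^2=0$ and $e(L_i^{-1})=-\bx_i$.

Every smoothing $M$ of $P$ has $p_1(M)=0$, because rational Pontryagin classes are topological invariants \cite{Nov} and $\oH^4(P;\bfZ)$ is torsion free. Hence $\int_M$ is defined, and $\int_M\bx_1\cdots\bx_n=1$. For $S\subset[n]$ with $|S|=5$, we define $u_S(M)\in\bfF_3$ by
\begin{equation}\label{eq:u}
\int_M\prod_{i\notin S}\bx_i=u_S(M)\cdot[\Sigma]\in\pi_{10}\bfR.
\end{equation}
These numbers depend only on the concordance class of $M$. We regard them as a vector $u(M)$ in the $\bfF_3$-vector space $V$ of functions on the five-element subsets of $[n]$.

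Let $k_S\colon P\ra S^{10}$ be the projection to the factors indexed by $S$, followed by the collapse to their smash product. We obtain a homomorphism
\[\iota\colon V\lra[P,\TopO],\qquad v\longmapsto\sum_Sv_S\cdot k_S^*\Sigma.\]
Write $P_\phi$ for a smoothing with difference class $\phi\in[P,\TopO]$.

\begin{lem}\label{lem:equi}
We have $u(P_{\phi+\iota(v)})=u(P_\phi)+v$ and $u(P)=0$. Consequently, every element of $V$ is attained by the same number of concordance classes, and $u(P_{\iota(v)})=v$.
\end{lem}

\begin{proof}
Let $Y\cong(S^2)^5$ be the submanifold of $P$ on which all coordinates outside $S$ equal the basepoint. It has a neighbourhood $Y\times\mathbb{R}^{2n-10}$. By the product structure theorem and the concordance extension theorem \cite[Essay I]{KS}, we can change $P_\phi$ by a concordance so that near $Y$ it is the product of $\mathbb{R}^{2n-10}$ with the smoothing $Y_\phi$ of $Y$ that has difference class $\phi|_Y$. The class $\prod_{i\notin S}\bx_i$ is pulled back from the generator of $\bfR^{2n-10}(S^{2n-10})$ along the collapse map of this neighbourhood. The left side of \eqref{eq:u} is thus the class of $Y_\phi$ with its unique $p_1$-structure.

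For $\phi=0$ this class vanishes, since $(S^2)^5$ bounds $D^3\times(S^2)^4$. The restriction of $k_{S'}$ to $Y$ has degree one if $S'=S$ and is constant otherwise. Adding $\iota(v)$ to $\phi$ therefore replaces $Y_\phi$ by its connected sum with $v_S\cdot\Sigma$, which adds $v_S\cdot[\Sigma]$ to its bordism class.
\end{proof}

\begin{lem}\label{lem:perm}
Let $f$ be an orientation-preserving diffeomorphism of a smoothing $M$ of $P$. There are a permutation $\sigma$ of $[n]$ and signs $\epsilon_i$ with $f^*x_i=\epsilon_ix_{\sigma(i)}$, and
\[u_S(M)=\Big(\prod_{i\notin S}\epsilon_i\Big)u_{\sigma(S)}(M)\quad\text{for all }S.\]
\end{lem}

\begin{proof}
The first claim holds since the $\pm x_i$ are the only primitive classes in $\oH^2(P;\bfZ)$ that square to zero. It implies $f^*\bx_i=e(f^*L_i)=\epsilon_i\bx_{\sigma(i)}$. By uniqueness of $p_1$-structures we have $\int_M\circ f^*=\int_M$, so the second claim follows from \eqref{eq:u}.
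\end{proof}

\section{The twist of a periodic diffeomorphism}
Let $G=\bfZ/3$. In this section, $M$ is a closed connected oriented $d$-manifold whose integral cohomology is free and concentrated in even degrees, and $G$ acts smoothly on $M$ and trivially on $\oH^*(M;\bfZ)$. We study the Borel construction
\[M\lra E=S^\infty\times_GM\lra B=S^\infty/G\]
and its vertical tangent bundle $T_v$. Fix a generator $t\in\oH^2(B;\bfZ)$, so that $\oH^*(B;\bfZ)=\bfZ[t]/(3t)$.

The integral Serre spectral sequence of $E\ra B$ is concentrated in even total degrees, so it collapses. Every class of $M$ therefore extends to $E$. If $z_1,\dots,z_m\in\oH^2(E;\bfZ)$ restrict to a basis of $\oH^2(M;\bfZ)$, then
\begin{equation}\label{eq:kernel}
\ker\big(\oH^4(E;\bfZ)\ra\oH^4(M;\bfZ)\big)=\bfF_3\{tz_1,\dots,tz_m,t^2\}.
\end{equation}
Indeed, the spectral sequence shows that these classes generate the kernel and that it has order $3^{m+1}$, and they are all annihilated by $3$.

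\subsection{Triviality of the action}
For smoothings of $P$, the ring $\oH^*(E;\bfZ)$ recognises the trivial action.

\begin{lem}\label{lem:trivial}
Suppose that $M$ is a smoothing of $P$ and that the classes $x_i$ extend to classes $\tilde x_i\in\oH^2(E;\bfZ)$ with $\tilde x_i^2=0$. Then $G$ acts trivially on $M$.
\end{lem}

\begin{proof}
By the Leray--Hirsch theorem, the squarefree monomials in the $\tilde x_i$ are a basis of $\oH^*(E;\bfF_3)$ over $\oH^*(B;\bfF_3)$. In particular, no power of $t$ annihilates $\tilde x_1\cdots\tilde x_n$. By the localisation theorem \cite[Chapter 3]{AP}, there is a component $F$ of the fixed set such that this product is nonzero in $\oH^*(F\times B;\bfF_3)$. By the K\"unneth theorem, the restriction of $\tilde x_i$ to $F\times B$ has the form $v_i+k_it$ with $v_i\in\oH^2(F;\bfZ)$ and $k_i\in\bfF_3$. Restricting the equation $\tilde x_i^2=0$ to a point of $F$ gives $k_i=0$. Thus $v_1\cdots v_n$ is nonzero in $\oH^{2n}(F;\bfF_3)$. The closed submanifold $F$ must then have dimension $2n$, so $F=M$.
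\end{proof}

\subsection{Detecting the twist in bordism}
The following lemma is the form in which we use the calculation behind Krannich's collar twist.

\begin{lem}\label{lem:twist}
Let $\xi$ be an oriented virtual bundle over a finite complex $X$ with a $p_1$-structure $\theta$, and let $f\colon X\ra S^3$ be a map. Write $[f]\in\bfR^3(X)$ for the pullback of the standard generator. Then $\xi$ has a $p_1$-structure $\theta'$ that differs from $\theta$ by $\pm2f^*[S^3]\in\oH^3(X;\bfZ_{(3)})$ and satisfies
\[U_{\theta'}=(1+\nu\cdot[f])\cdot U_\theta.\]
The sign does not depend on $X$, $\xi$, or $f$.
\end{lem}

\begin{proof}
The composite $\gamma\circ f\colon X\ra\SO$ is a stable automorphism of $\xi$, and we let $\theta'$ be the pullback of $\theta$ along it. The difference of the two structures is the pullback along $\gamma\circ f$ of the cohomology suspension of $p_1$. This is $\pm2f^*[S^3]$, as $p_1$ takes the value $\pm2$ on a generator of $\pi_4\BSO$. On the Thom spectrum, the automorphism acts by multiplication with the unit $J\circ\gamma\circ f$ in the zeroth stable cohomotopy ring of $X$. This unit is the pullback of $1+\nu\in\bfS^0(S^3)$ along $f$.
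\end{proof}

Now assume that $p_1(M)=0$, and let $W$ be a complex vector bundle over $E$ with $p_1(W|_M)=0$. The class $p_1(W)-p_1(T_v)$ lies in the group \eqref{eq:kernel}. It measures the failure of the $p_1$-structure on $W-T_v$ to extend from a fibre to the whole family. We show that its leading term is constrained by string bordism.

\begin{prop}\label{prop:key}
Let $m_1,\dots,m_l$ and $c$ be integers, let $f_1,\dots,f_l\colon M\ra S^2$ be maps, and let $\tilde y\in\oH^2(E;\bfZ)$ extend $\sum_km_kf_k^*[S^2]$. Write $\by=\sum_km_k[f_k]\in\bfR^2(M)$.
\begin{enumerate}
\item If $p_1(W)-p_1(T_v)=t\tilde y+ct^2$, then $\nu\cdot\int_M\by\cdot e(W|_M)$ is divisible by $3$ in $\pi_*\bfR$.
\item If $p_1(W)-p_1(T_v)=ct^2$, then $c\,\nu\cdot\int_Me(W|_M)$ is divisible by $3$ in $\pi_*\bfR$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat both parts together, setting $j=1$ in the first and $j=2$ in the second. Let $\tilde z\in\oH^{4-2j}(E;\bfZ)$ and $\mathbf z\in\bfR^{4-2j}(M)$ be $\tilde y$ and $\by$ for $j=1$, and the integer $c$ for $j=2$. Write $z=\tilde z|_M$, $\xi=W-T_v$, and $m=d-2\operatorname{rk}_{\mathbb C}W$.

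The space $B$ has a cell structure with one cell in each dimension, whose skeleta satisfy $B_{2j-1}=S^{2j-1}/G$ and $B_{2j}=B_{2j-1}\cup_qD^{2j}$, where $q\colon S^{2j-1}\ra B_{2j-1}$ is the covering map. Write $E_k$ for the restriction of $E$ to $B_k$. On $E_{2j}$ we have $p_1(\xi)=t^j\tilde z$, and this class vanishes on $E_{2j-1}$.

A $p_1$-structure $\theta$ on $\xi|_{E_{2j-1}}$ gives a class $\omega\in\bfR^{-m}(B_{2j-1})$, namely the composite
\[\Sigma^\infty_+B_{2j-1}\lra E_{2j-1}^{-T_v}\lra E_{2j-1}^{\,\xi}\overset{U_\theta}{\lra}\Sigma^{-m}\bfR\]
of the fibrewise Pontryagin--Thom collapse, the zero section of $W$, and the Thom class. We choose $\theta$ suitably and calculate $q^*\omega$ in two ways.

The characteristic map of the $2j$-cell lifts to $S^\infty$. This identifies the pullback of $E$ to $D^{2j}$ with $M\times D^{2j}$, and the pullbacks of $W$ and $T_v$ with the bundles induced from $W|_M$ and $TM$. Over $M\times S^{2j-1}$, the bundle $\xi$ now has two $p_1$-structures: the pullback $q^*\theta$, and the structure $\theta_0$ induced by the unique one on $\xi|_M$. Their difference lies in
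\[\oH^3(M\times S^{2j-1};\bfZ_{(3)})\cong\oH^{4-2j}(M;\bfZ_{(3)})\cong\oH^4(E_{2j},E_{2j-1};\bfZ_{(3)}),\]
and up to sign it is the relative first Pontryagin class of $(\xi,\theta)$. As $\theta$ varies, the relative class runs through all preimages of $p_1(\xi)$ in $\oH^4(E_{2j},E_{2j-1};\bfZ_{(3)})$, by the exact sequence of the pair. Since $t^j$ is, up to sign, the class of the cochain dual to the $2j$-cell, one of $\pm z$ is such a preimage. Since $3t=0$, so is one of $\pm2z$.

The stable class $\mathbf z$ is represented by a map $M_+\wedge S^{2j-1}\ra S^3$. For $j=1$ this is the sum $\sum_km_k(f_k\wedge S^1)$, and for $j=2$ it is the projection to $S^3$ followed by a map of degree $c$. We apply Lemma~\ref{lem:twist} to $\theta_0$ and to this map or its negative. It follows that we can choose $\theta$ such that
\[U_{q^*\theta}=(1\pm\nu\cdot\mathbf z\times s)\cdot U_{\theta_0},\]
where $s$ is the standard generator of $\tilde\bfR^{2j-1}(S^{2j-1})$. The construction of $\omega$ is natural in the base, so
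\begin{equation}\label{eq:omega}
q^*\omega=\Big(\int_Me(W|_M)\Big)\cdot1\pm\Big(\nu\cdot\int_M\mathbf z\cdot e(W|_M)\Big)\cdot s.
\end{equation}

On the other hand, the class of $q$ in the $3$-local reduced stable homotopy group $\pi^s_{2j-1}(B_{2j-1})_{(3)}$ is divisible by $3$. To see this, note that $q$ has degree $3$, so it suffices to show that the Hurewicz map of this group is an isomorphism. For $j=1$ this is clear. For $j=2$ it holds because $B_3$ is obtained by attaching a $3$-cell to the Moore space $S^1\cup_3e^2$, whose $3$-local stable homotopy groups vanish in degrees $2$ and $3$. Hence $q^*$ takes the reduced cohomology of $B_{2j-1}$ to multiples of $3$, and the coefficient of $s$ in \eqref{eq:omega} is divisible by $3$.
\end{proof}

\begin{rem}\label{rem:sphere}
For $M=\Sigma$ and $W=0$, the second part of Proposition~\ref{prop:key} says that $p_1(T_v)=0$. Restricting to a fixed point, we recover the condition that the fixed set of an action of $\bfZ/3$ on $\Sigma$ has codimension divisible by $6$. This leaves room for a nontrivial action.
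\end{rem}

\section{Detecting exotic smooth structures in periodic diffeomorphisms}
We now apply Proposition~\ref{prop:key} to sums of line bundles over smoothings of $P$. The bundles whose zero sets in a fibre have dimension $0$ and $2$ determine $p_1(T_v)$. Those with zero sets of dimension $10$ and $12$ then give the equations.

\begin{proof}[Proof of Theorem~\ref{thm:equations}]
Let $E$ be the Borel construction of the action of $G$ generated by the given diffeomorphism, and write $u_S=u_S(M)$. Choose extensions $\tilde x_i\in\oH^2(E;\bfZ)$ of the $x_i$. By \eqref{eq:kernel}, there are unique $a_{ij},c_i,b_j,c\in\bfF_3$ with
\[\tilde x_i^2=t\sum_ja_{ij}\tilde x_j+c_it^2\qquad\text{and}\qquad p_1(T_v)=t\sum_jb_j\tilde x_j+ct^2.\]
Replacing $\tilde x_i$ by $\tilde x_i+kt$ adds $2k$ to $a_{ii}$ and leaves the other entries of the matrix $(a_{ij})$ unchanged. We may therefore assume that $a_{ii}=0$ for all $i$.

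For $T\subset[n]$, let $W_T$ be the sum of the line bundles over $E$ with first Chern classes $\tilde x_i$ for $i\notin T$. Then $e(W_T|_M)=\prod_{i\notin T}\bx_i$ and
\begin{equation}\label{eq:level}
p_1(W_T)-p_1(T_v)=t\sum_j\Big(\sum_{i\notin T}a_{ij}-b_j\Big)\tilde x_j+\Big(\sum_{i\notin T}c_i-c\Big)t^2.
\end{equation}
We lift the coefficients to integers and apply the first part of Proposition~\ref{prop:key}, with the projections $P\ra S^2$ as the maps $f_k$. As $\bx_j^2=0$, this shows that
\begin{equation}\label{eq:first}
\sum_{j\in T}\Big(\sum_{i\notin T}a_{ij}-b_j\Big)\cdot\nu\cdot\int_M\ \prod_{i\notin T\setminus\{j\}}\bx_i\quad\text{is divisible by }3.
\end{equation}

For $T=\{j\}$ the integral is $1$, and $\nu$ generates $\pi_3\bfR\cong\bfZ/3$. Since $a_{jj}=0$, we obtain
\[b_j=\sum_{i\in[n]}a_{ij}.\]
For $|T|=6$, the coefficient in \eqref{eq:first} is thus $-\sum_{i\in T}a_{ij}$, and the integral is $u_{T\setminus\{j\}}\cdot[\Sigma]$. By Theorem~\ref{thm:input}, the product $\nu\cdot[\Sigma]$ generates $\pi_{13}\bfR\cong\bfZ/3$, so
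\[\sum_{i,j\in T}a_{ij}\,u_{T\setminus\{j\}}=0.\]
If the matrix $(a_{ij})$ is nonzero, then this is the first alternative.

Suppose that $(a_{ij})=0$. Then all $b_j$ vanish, so \eqref{eq:level} is a multiple of $t^2$ and the second part of Proposition~\ref{prop:key} applies. For $T=\varnothing$ it gives $c=\sum_ic_i$. For a five-element subset $T=S$ it then gives $u_S\sum_{i\in S}c_i=0$. Finally, the vector $(c_i)$ is nonzero, for otherwise $\tilde x_i^2=0$ for all $i$, and the diffeomorphism would be the identity by Lemma~\ref{lem:trivial}. This is the second alternative.
\end{proof}

To count the solutions of these equations, we use an elementary estimate.

\begin{lem}\label{lem:count}
Let $I$ be a set with $m\ge6$ elements and $h\colon I\ra\bfF_3$ a nonzero function. At least $\binom{m-2}{4}$ five-element subsets $S\subset I$ satisfy $\sum_{i\in S}h(i)\neq0$.
\end{lem}

\begin{proof}
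If $h$ is constant, then all $\binom m5$ subsets do, since $5$ is a unit in $\bfF_3$. Otherwise, choose $i,i'$ with $h(i)\neq h(i')$. For every four-element subset $A\subset I\setminus\{i,i'\}$, the sum is nonzero on at least one of $A\cup\{i\}$ and $A\cup\{i'\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:circle}]
Put $N=\binom{n-3}{4}$. We exhibit three families of linear subspaces of $V$, each subspace of codimension at least $N$, whose union contains $u(M)$ whenever $M$ has a diffeomorphism of order $3$.

For a nonzero matrix $a=(a_{ij})$ with zero diagonal, let $V_a$ be the solution space of the equations in the first part of Theorem~\ref{thm:equations}. Choose $j$ such that the function $i\mapsto a_{ij}$ on $[n]\setminus\{j\}$ is nonzero. For a five-element subset $S$ not containing $j$, the equation indexed by $T=S\cup\{j\}$ has the form
\[\Big(\sum_{i\in S}a_{ij}\Big)u_S+\big(\text{a combination of coordinates }u_{S'}\text{ with }j\in S'\big)=0.\]
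Those equations in which the first coefficient is nonzero are linearly independent, and there are at least $N$ of them by Lemma~\ref{lem:count}.

For a nonzero vector $c=(c_i)$, let $V_c$ be the solution space of the equations in the second part of Theorem~\ref{thm:equations}. By Lemma~\ref{lem:count}, it has codimension at least $\binom{n-2}{4}\ge N$.

For a permutation $\sigma$ of order $3$ and signs $\epsilon=(\epsilon_i)$, let $V_{\sigma,\epsilon}$ be the solution space of the equations in Lemma~\ref{lem:perm}. Choose a $3$-cycle of $\sigma$ and an element $i$ of it. There are $N$ five-element subsets $S$ that meet the cycle exactly in $i$. For these, $\sigma(S)$ meets the cycle exactly in $\sigma(i)$, so the corresponding equations involve disjoint pairs of distinct coordinates and are linearly independent.

Now let $f$ be a diffeomorphism of order $3$ of a smoothing $M$. It preserves the orientation, as its order is odd. If the permutation $\sigma$ of Lemma~\ref{lem:perm} is nontrivial, then it has order $3$ and $u(M)\in V_{\sigma,\epsilon}$. Otherwise $\epsilon_i^3=1$ for all $i$, so $f$ acts trivially on cohomology, and $u(M)$ lies in some $V_a$ or $V_c$ by Theorem~\ref{thm:equations}.

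The number of these subspaces is at most
\[3^{n(n-1)}+3^n+2^nn!\le3^{n(n-1)+1},\]
so their union makes up a proportion of at most $3^{n(n-1)+1-N}$ of $V$. By Lemma~\ref{lem:equi}, the same bound holds for the proportion of concordance classes $M$ for which $u(M)$ lies in the union. The exponent equals $-53$ for $n=13$, and passing from $n$ to $n+1$ changes it by $2n-\binom{n-3}{3}$, which is negative for $n\ge13$. This proves Theorem~\ref{thm:main}.

Every compact Lie group of positive dimension contains a circle, and hence an element of order $3$. A nontrivial circle action induces an effective action of a quotient circle, and the isometry group of a closed Riemannian manifold is a compact Lie group acting smoothly. Corollary~\ref{cor:circle} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders}]
Choose $v\in V$ outside the subspaces of the preceding proof, and let $M=P_{\iota(v)}$. Then $u(M)=v$ by Lemma~\ref{lem:equi}, so $M$ has no diffeomorphism of order $3$, and hence none of order divisible by $3$.

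Let $r$ be prime to $3$, and write $P=S^2\times P_{n-1}$. Separating the subsets $S$ that contain $1$ from those that do not, we have
\[\iota(v)=\mathrm{pr}^*\phi_0+\kappa^*\phi_1\quad\text{with}\quad\phi_0\in[P_{n-1},\TopO],\quad\phi_1\in[S^2\wedge(P_{n-1})_+,\TopO],\]
where $\mathrm{pr}$ is the projection, $\kappa$ is the collapse map, and $3\phi_1=0$. In particular, $\phi_1=r\psi$ for $\psi=\pm\phi_1$.

Let $Q$ be a smoothing of $P_{n-1}$ with difference class $\phi_0$. Let $\rho$ be a rotation of $S^2$ of order $r$, and choose a disc $D\subset S^2$ whose $r$ images under the powers of $\rho$ are disjoint. By Section~\ref{sec:smoothing}, there is a smooth structure on $D\times Q$ that agrees with the product structure near the boundary and has difference class $\psi$. Transport it to the other discs by the powers of $\rho\times\mathrm{id}$, and keep the product structure on the rest of $S^2\times Q$. For the resulting smoothing of $P$, the map $\rho\times\mathrm{id}$ is a diffeomorphism of order $r$. The collapse maps of the $r$ discs are homotopic, so this smoothing has difference class $\mathrm{pr}^*\phi_0+r\kappa^*\psi=\iota(v)$. It is therefore diffeomorphic to $M$.
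\end{proof}

\end{document}
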